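\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\dv}{\operatorname{div}}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\pf}{\smallskip\noindent\textbf{Proof:} }
\newcommand{\rk}{\smallskip\noindent\textbf{Remarks:} }

\begin{document}
\title[]{Oscillations near initial time and forward self-similar solutions of the Navier-Stokes equations for arbitrary homogeneous data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
We prove that in every dimension $n\ge2$, every divergence-free $(-1)$-homogeneous distribution is the initial value of infinitely many scale-invariant solutions of the Navier-Stokes equations which are smooth for $t>0$. For $n\ge 3$ we determine exactly the data for which such a solution can be locally square integrable up to $t=0$. They include all divergence-free scale-invariant fields in $BMO^{-1}$. The main tool is an approximation theorem for oscillating data, which preserves the Leray-Schauder degree.

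\section{Introduction}
Let $n\ge2$. This paper concerns the initial value problem
\begin{eqnarray}
\left.\begin{array}{rcl}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p&=&0\\ \dv u&=&0
\end{array}\right\}&&\quad\hbox{in }R^n\times(0,\infty),\label{ns}\\
u(\cdot,0)=u_0\quad&&\quad\hbox{in }R^n.\label{ic}
\end{eqnarray}
A solution is {\it scale-invariant}, or forward self-similar, if
\[
u(x,t)=\frac1{\sqrt t}\,U\Big(\frac x{\sqrt t}\Big),\qquad p(x,t)=\frac1t\,P\Big(\frac x{\sqrt t}\Big).
\]
We call $U$ its profile. If such a solution has a limit $u_0$ in distributions as $t\to0+$, then $u_0$ is divergence free and $(-1)$-homogeneous.

Jia and \v Sver\'ak \cite{JS} proved that for $n=3$ a smooth scale-invariant solution exists if $u_0$ is also locally H\"older continuous away from the origin. Our first result is that the two necessary conditions alone are sufficient. Let $S$ denote the unit sphere.

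\begin{theorem}\label{thm1}
Let $n\ge2$ and let $u_0$ be a $(-1)$-homogeneous distribution with $\dv u_0=0$ in $R^n$. Then (\ref{ns}) has infinitely many scale-invariant solutions $u\in C^\infty(R^n\times(0,\infty))$ such that
\[
\lim_{y\to\infty}U(y)=0,\qquad \lim_{t\to0+}u(\cdot,t)=u_0\ \hbox{ in }\mathcal S'(R^n).
\]
Suppose further that $n=3$, that $\Gamma\subset S$ is open and nonempty, and that $u_0|_S$ is continuous outside a compact set $\Sigma\subset\Gamma$. Then the solutions can be chosen continuous up to $t=0$ on the cone $\{x\ne0:x/|x|\notin\Gamma\}$. If $u_0|_S\in C^\gamma_{\rm loc}(S\setminus\Sigma)$, $0<\gamma<1$, then $u(\cdot,t)$ stays bounded in $C^\gamma_{\rm loc}$ in the interior of this cone as $t\to0+$.
\end{theorem}

For $n=3$ the theorem of \cite{JS} had been extended to data in $L^{3,\infty}$ \cite{BT1}, in $\dot B^{-1+3/p}_{p,\infty}$ with $3<p<\infty$ \cite{BT2,AB}, and in $L^2_{\rm loc}$ \cite{CW,BT3}. Smooth solutions for large data are also known for $n=2$ and H\"older data \cite{AGKR,GLX}, for $n=4$ and Lipschitz data \cite{LMZ}, and for $n\ge5$ and $C^3$ data \cite{LZZ}. For general scale-invariant data in $BMO^{-1}$, existence was, as far as we know, available only under a smallness condition \cite{KT}.

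\smallskip
Our second topic is whether the nonlinear term can be integrated up to the initial time. By a {\it weak solution} of (\ref{ns}), (\ref{ic}) we mean a divergence-free $u\in L^2_{\rm loc}(R^n\times[0,\infty))$ with
\begin{equation}\label{weak}
\int_0^\infty\!\!\int_{R^n}\big(u\cdot(\partial_t+\Delta)\Psi+u\otimes u:\nabla\Psi\big)\,dxdt+(u_0,\Psi(\cdot,0))=0
\end{equation}
for all divergence-free $\Psi\in C_c^\infty(R^n\times[0,\infty))$.

\begin{theorem}\label{thm2}
Let $n\ge3$ and let $u_0$ be a divergence-free $(-1)$-homogeneous distribution. The following are equivalent.

\noindent{\rm (A)} There is a scale-invariant weak solution of (\ref{ns}), (\ref{ic}).

\noindent{\rm (B)} $u_0=\dv F+\nabla q$, where $F\in L^1_{\rm loc}(R^n)$ is a symmetric $0$-homogeneous matrix field and $q$ is a distribution.

\noindent{\rm (C)} There are infinitely many scale-invariant weak solutions which have smooth bounded profiles, tend to $u_0$ in $\mathcal S'$ as $t\to0+$, and satisfy
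\begin{equation}\label{mild}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\PP\dv(u\otimes u)(s)\,ds
\end{equation}
with an absolutely convergent space-time integral.

Condition {\rm (B)} holds if $u_0\in W^{-1,p}_{\rm loc}$ for some $p>1$, in particular if $u_0\in BMO^{-1}$ or if $u_0$ is a locally finite measure.
\end{theorem}

We have no a priori estimate for data this rough. Its role is taken by the following principle, whose precise form is Theorem \ref{step}.

\medskip\noindent
{\bf (W)} {\sl A change of the initial data, even a large one, can be offset by a rapidly oscillating wave, so that the profile is almost unchanged on any given ball.}

\medskip
Heuristically, a wave with angular frequency $N$ and amplitude $Nb/|x|$ is dissipated by the time $t\sim|x|^2/N^2$. While it decays, its Reynolds stress adds $-\PP\dv(b\otimes b)$ to the velocity. In the profile all this happens at $|y|\gtrsim N$. By using infinitely many waves, placed farther and farther out, we move the data to $u_0$ while the profiles converge.

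This transfer from high to low frequencies is not new. It underlies the norm inflation of Bourgain and Pavlovi\'c \cite{BP} and the non-uniqueness theorems of Coiculescu and Palasek \cite{CP} and of Cheskidov, Dai and Palasek \cite{CDP}. Closest to our use of it is the work of Cheskidov and Hou \cite{CH}, who iterate it on the torus to obtain solutions, smooth for $t>0$, from infinite-energy data in divergence form. Spreading a stress over many weak waves appears in \cite{BP,CLY}. Rank-one decompositions and concentrated waves come from convex integration \cite{Nash,BV}. Our task here is to make the mechanism exactly scale-invariant. The profile equation is elliptic, so each wave changes the solution everywhere, and the linearization at a large solution may be degenerate. We deal with this by carrying the Leray-Schauder degree, used in \cite{JS}, through the iteration.

\smallskip
The non-uniqueness in both theorems occurs even for $u_0=0$. It is therefore different from the non-uniqueness in the energy class suggested in \cite{JS}, for which see \cite{HWY}. We do not prove that our solutions have locally bounded energy near $t=0$, or that they have finite Koch-Tataru norm when $u_0\in BMO^{-1}$. We also do not know whether the arbitrarily small neighborhood $\Gamma$ of $\Sigma$ can be replaced by $\Sigma$ itself in the existence statement.

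\smallskip
Section 2 sets up the degree for continuous data. In Section 3 we construct the waves and prove (W). Theorems \ref{thm1} and \ref{thm2} are proved in Sections 4 and 5.

\smallskip\noindent
\textbf{Notation:} We write $B_R=\{|x|<R\}$, $Q=B_1\times(0,1)$, $\jp y=1+|y|$, $(u\otimes v)_{ij}=u_iv_j$, $(\nabla v)_{ij}=\partial_jv_i$ and $(\dv F)_i=\partial_jF_{ij}$. Matrices carry the Euclidean norm, and $\PP$ is the Helmholtz projection. The profiles of $u,v,w$ are $U,V,W$. A homogeneous distribution $f$ of degree $d>-n$ is identified with its restriction to $S$ by
\begin{equation}\label{hom}
(f,\psi)=\Big(f|_S,\int_0^\infty r^{d+n-1}\psi(r\,\cdot)\,dr\Big).
\end{equation}
In particular it is tempered and is determined by its values away from the origin; see \cite[Section 3.2]{Hor}. We say that it is supported in $\Gamma\subset S$ if $f|_S$ is. Constants $C$ never depend on the frequency $N$ of the wave under consideration.

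\section{Forward self-similar solutions with continuous initial data}
Let $k(x,t)$ and $K(x,t)$ be the kernels of $e^{t\Delta}\PP$ and $e^{t\Delta}\PP\dv$. We use the classical bounds
\begin{equation}\label{oseen}
|k(x,t)|\le C(|x|+\sqrt t)^{-n},\qquad|\nabla^lK(x,t)|\le C_l(|x|+\sqrt t)^{-n-1-l}.
\end{equation}
For a matrix field $f$ put $\G f(t)=\int_0^tK(t-s)*f(s)\,ds$. We call $f$ scale-invariant if $f(x,t)=t^{-1}f(x/\sqrt t,1)$. In that case $\G f$ is a scale-invariant vector field. For scale-invariant vector or matrix fields, continuous for $t>0$, set
\[
\|v\|_\gamma=\sup_y\,\jp y^\gamma|v(y,1)|.
\]
Let $X$ be the Banach space of such vector fields with $\|v\|_{1/2}<\infty$. The symbol $\|\cdot\|_\infty$ keeps its usual meaning.

\begin{lemma}{\rm (Weighted estimates)}\label{ker}
Let $0<\gamma<2$. For $0<s<1$ and $D\ge0$,
\begin{equation}\label{int}
\int_{|z-y|\ge D}\frac{dz}{(|y-z|+\sqrt{1-s})^{n+1}(|z|+\sqrt s)^{\gamma}}\le\frac{C\jp y^{-\gamma}}{D+\sqrt{1-s}}.
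\end{equation}
Moreover, $\|\G f\|_\gamma+\|\G f(\cdot,1)\|_{C^{1/2}(R^n)}\le C\|f\|_\gamma$.
\end{lemma}
\pf The bound is clear for the part of the integral where $|z|+\sqrt s\ge\jp y/4$. On the remaining part, $|y-z|+\sqrt{1-s}\ge\jp y-|z|-\sqrt s\ge\frac34\jp y$. This part thus contributes at most $C\jp y^{-1-\gamma}$, and it is empty unless $D\le2\jp y$. This gives (\ref{int}).

Since $|f(z,s)|\le\|f\|_\gamma s^{\gamma/2-1}(|z|+\sqrt s)^{-\gamma}$, the bound for $\|\G f\|_\gamma$ follows by taking $D=0$ and integrating in $s$. The H\"older bound follows in the same way from
\[
|K(x,t)-K(x',t)|\le C|x-x'|^{\frac12}t^{-\frac14}\big((|x|+\sqrt t)^{-n-1}+(|x'|+\sqrt t)^{-n-1}\big).\qed
\]

Let $\mathcal C$ be the space of $(-1)$-homogeneous fields which are divergence free in $R^n$ and continuous away from the origin. For $a\in\mathcal C$ we have $\|e^{t\Delta}a\|_1\le C\sup_S|a|$. Define $\F_a:X\to X$ by
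\[
\F_a(v)=v-e^{t\Delta}a+\G(v\otimes v).
\]
By Lemma \ref{ker} with $\gamma=1$ and the Arzel\`a-Ascoli theorem, the bilinear map $(u,v)\mapsto\G(u\otimes v)$ is continuous and compact on $X\times X$. So $\F_a$ is a compact perturbation of the identity, and it is proper on closed bounded sets. Two applications of the lemma show that a zero $u$ of $\F_a$ satisfies
\begin{equation}\label{boot}
\|u\|_1+\|u-e^{t\Delta}a\|_{3/2}\le C(a,\|u\|_{1/2}).
\end{equation}
In particular $|u-e^{t\Delta}a|\le Ct^{1/4}|x|^{-3/2}$, so $u(\cdot,t)\to a$ in $L^1_{\rm loc}$ and uniformly on $S$. Also
\begin{equation}\label{restart}
u(t)=e^{(t-t_0)\Delta}u(t_0)-\int_{t_0}^tK(t-s)*(u\otimes u)(s)\,ds,\qquad 0<t_0<t.
\end{equation}
Bounded divergence-free solutions of (\ref{restart}) are smooth for $t>t_0$ and solve (\ref{ns}); see \cite[Section 4]{KNSS}. If $u$ is scale-invariant, the pressure can be taken to be $t^{-1}p(x/\sqrt t,1)$.

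\begin{definition}
Let $a\in\mathcal C$ and let $O\subset X$ be open and bounded. The pair $(a,O)$ is {\it admissible} if $\F_a\ne0$ on $\partial O$ and $\deg(\F_a,O,0)\ne0$. The set of zeros of $\F_a$ in $O$ is then compact and nonempty. We denote it by $\Z(a,O)$.
\end{definition}

\begin{lemma}{\rm (Starting pairs)}\label{start}
There is an admissible pair $(a,O)$ in each of the following cases: {\rm i)} $a=0$; {\rm ii)} $n=3$ and $a\in\mathcal C$; {\rm iii)} $n=2$ and $a\in\mathcal C$ is smooth on $S$.
\end{lemma}
\pf i) Since $\|\G(v\otimes v)\|_{1/2}\le C\|v\|_{1/2}^2$, the degree of $\F_0$ on any small ball about $0$ is $1$.

ii) This is the argument of \cite{JS}. Let $\F_{\lambda a}(u)=0$ with $0\le\lambda\le1$, and put $M=\sup_S|a|$. By (\ref{boot}), $|u|\le C(u)(|x|+\sqrt t)^{-1}$, so the pressure given by Riesz transforms satisfies $\|p(t)\|_{L^2}\le C(u)t^{-1/4}$. The local energy identity then shows that $u$ is a Leray solution in the sense of \cite[Definition 3.1]{JS}. We use two results on such solutions.

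First, by \cite[Lemma 3.1]{JS}, the energy and dissipation on unit balls up to a time $T(M)$ are at most $C\sup_{x_0}\int_{|x-x_0|<1}|\lambda a|^2$. Hence $u=0$ if $\lambda=0$, and $\|U\|_{H^1(B_R)}\le C(M,R)$ in general. Interior estimates for the stationary system satisfied by $U$ give $\sup_{B_R}|U|\le C(M,R)$, as in the proof of \cite[Theorem 4.1]{JS}.

Second, let $|x_0|=8$. By \cite[Theorem 3.1]{JS} with exponent $6$, for $t\le T(M)$ the solution $u$ differs near $x_0$ by at most $C(M)$ from a mild solution whose data have $L^6(R^3)$ norm at most $C(M)$. Thus $|u(x_0,t)|\le C(M)t^{-1/4}$, that is, $|U(y)|\le C(M)|y|^{-1/2}$ for $|y|\ge8/\sqrt{T(M)}$.

Together these give $\|u\|_{1/2}\le C(M)$. On a large ball $\F_a$ therefore has the same degree as $\F_0$, which is $1$.

iii) By \cite[Proposition 2.3]{AGKR}, the solutions of $u-e^{t\Delta}a+\lambda\G(u\otimes u)=0$, $0\le\lambda\le1$, with $\|u-e^{t\Delta}a\|_{3/2}<\infty$ satisfy $\|u-e^{t\Delta}a\|_{3/2}\le C(a)$. As in (\ref{boot}), this covers all solutions in $X$. So the degree on a large ball is $1$.\qed

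\section{Scale-invariant waves near initial time}
We now construct the waves. Call $(b,\phi)$ an {\it elementary pair} if $b$ is a $0$-homogeneous vector field, smooth away from the origin, and $\phi$ is a smooth $0$-homogeneous function on a conic neighborhood of ${\rm supp\,}b\setminus\{0\}$, on which
\[
\nabla\phi\ne0,\qquad b\cdot\nabla\phi=0.
\]
The field $\dv(b\otimes b)$ lies in $L^{p_1}+L^{p_2}$ for $1<p_1<n<p_2<\infty$. On this space $\PP$ is bounded, commutes with dilations and preserves local smoothness. Hence $\PP\dv(b\otimes b)\in\mathcal C$.

Let $g$ be smooth and $2\pi$-periodic with $\fint g=0$ and $\fint g^2=2$. Let $G(\sigma,\tau)$ be the periodic solution of $G_\tau=G_{\sigma\sigma}$ with $G(\cdot,0)=g$. For $N\ge1$ and $\xi=\nabla\phi/|\nabla\phi|$, set
\begin{equation}\label{wave}
A=(b\otimes\xi-\xi\otimes b)\,G(N\phi,N^2|\nabla\phi|^2t),\qquad w=\dv A,\qquad w_0=w(\cdot,0).
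\end{equation}
The field $w$ is scale-invariant. It is divergence free because $A$ is antisymmetric, and $w_0\in\mathcal C$.

\begin{theorem}{\rm (Approximation theorem)}\label{step}
Let $(a,O)$ be admissible and fix $b,\phi,g$. For all large $N$ the pair
\[
a'=a+\PP\dv(b\otimes b)+w_0,\qquad O'=O+w
\]
is admissible. Let $u'\in\Z(a',O')$, and let $u$ be a {\rm parent} of $u'$, by which we mean a point of $\Z(a,O)$ nearest to $u'-w$ in $X$. Then, as $N\to\infty$, uniformly in $u'$ and $u$:

\noindent{\rm i)} $\|u'-w-u\|_{1/2}=o(1)$, and $\sup_{B_R}|U'-U|=o(1)$ for each $R$;

\noindent{\rm ii)} $|U'(y)|\le\max\{|U(y)|,\|b\|_\infty\|g\|_\infty\}+o(1)$, uniformly in $y$;

\noindent{\rm iii)} $\|u'\otimes u'-u\otimes u\|_{L^1(Q)}\le\int_{B_1}|b|^2dx+o(1)$.
\end{theorem}

\rk Neither $a$ nor $b$ has to be small, and $\F_a$ may be degenerate at its zeros.

\medskip
The proof needs some bounds for $w$ and two lemmas. Here constants may depend on $b,\phi,g$. On the support of $b$, $|\nabla\phi|$ is comparable to $1/|x|$. The function $G$ and all its derivatives are $O(e^{-\tau})$. In particular, for $t>0$ the field $A$ is smooth and vanishes to infinite order at $x=0$.

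An $x$-derivative of $A$ costs a factor $N/|x|$ if it falls on the first argument of $G$. Otherwise it costs $1/|x|$, up to powers of $\tau$. The derivative $b\cdot\nabla$ annihilates the first argument. So, with $E=\exp(-\kappa N^2t/|x|^2)$ for a small fixed $\kappa>0$,
\begin{gather}
|w-N|\nabla\phi|\,G_\sigma b|\le C|x|^{-1}E,\qquad|w|\le CN|x|^{-1}E,\label{w1}\\
|\nabla w|+N|b\cdot\nabla w|\le CN^2|x|^{-2}E,\qquad|w\cdot\nabla w|\le CN^2|x|^{-3}E.\label{w2}
\end{gather}
In $H=(\partial_t-\Delta)A$ the terms of order $N^2$ cancel, so $|H|\le CN|x|^{-2}E$. Since $H$ is antisymmetric, $\PP$ acts trivially on $\dv H$, and Duhamel's formula gives
\begin{equation}\label{duh}
w=e^{t\Delta}w_0+\G H.
\end{equation}
Put $h(\rho)=\min\{\rho,1/\rho\}\le\rho^{1/2}$. Taking $t=1$ in these bounds, we find that $w\in X$ and
\begin{equation}\label{w3}
\begin{gathered}
|W(y)|\le Ch(|y|/N),\qquad\|H\|_{1/2}\le CN^{-1/2},\\
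\|w\otimes v\|_{1/2}\le CN^{-1/2}\|v\|_1.
\end{gathered}
\end{equation}
Integrating in time, and using $|v|\le\|v\|_{1/2}t^{-1/4}|x|^{-1/2}$, we find that uniformly in $x\ne0$
\begin{gather}
\int_0^\infty|H|\,dt\le CN^{-1},\qquad\int_0^\infty|w||v|\,dt\le CN^{-1/2}\|v\|_{1/2},\label{w4}\\
R_N:=\int_0^\infty w\otimes w\,dt=\beta(N\phi)\,b\otimes b+O(N^{-1}),\label{w5}
\end{gather}
where $\beta(\sigma)=\int_0^\infty G_\sigma^2\,d\tau$. The energy identity for $G$ gives $\fint\beta=\frac12\fint g^2=1$. As $\nabla\phi\ne0$, it follows that $R_N\to b\otimes b$ weakly-$*$ in $L^\infty$.

\begin{lemma}{\rm (Self-interaction of the wave)}\label{self}
As $N\to\infty$,
\[
\|\G(w\otimes w)-e^{t\Delta}\PP\dv(b\otimes b)\|_{1/2}\to0.
\]
\end{lemma}
\pf Let $J_N=\G(w\otimes w)(\cdot,1)$. It is enough to show that $|J_N|\le C\jp y^{-3/4}$ and that $J_N\to K(1)*(b\otimes b)$ locally uniformly.

For the bound, write $J_N=\int_0^1k(1-s)*(w\cdot\nabla w)(s)\,ds$. By (\ref{w2}),
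\[
\int_0^{1/2}|w\cdot\nabla w|(z,s)\,ds\le\frac C{|z|},\qquad\sup_{1/2\le s\le1}|w\cdot\nabla w|(z,s)\le\frac C{\jp z}.
\]
The function $k_1(x)=\int_0^{1/2}|k(x,t)|\,dt$ is locally integrable and at most $C|x|^{-n}$. Therefore
\[
|J_N(y)|\le C\int\Big(\frac{1}{\jp{y-z}^{n}|z|}+\frac{k_1(y-z)}{\jp z}\Big)dz\le C\,\frac{\log(2+|y|)}{\jp y}.
\]

For the convergence we use the kernel $K$. By (\ref{w1}),
\[
\sup_{1/2\le s\le1}|w(z,s)|^2+\int_0^\infty s^{1/4}|w(z,s)|^2ds\le C(|z|/N)^{1/2}.
\]
Hence the times $s\ge1/2$ contribute at most $CN^{-1/2}\jp y^{1/2}$ to each of $J_N$ and $K(1)*R_N$. For $s\le1/2$ we have $|K(x,1-s)-K(x,1)|\le Cs^{1/4}\jp x^{-n-1}$. It follows that
\[
|J_N-K(1)*R_N|(y)\le CN^{-1/2}\jp y^{1/2}.
\]
Finally, $K(1)\in L^1$, so $K(1)*R_N\to K(1)*(b\otimes b)$ locally uniformly.\qed

\begin{lemma}{\rm (Linearization at the wave)}\label{lin}
Let $Lv=\G(w\otimes v+v\otimes w)$. For large $N$ and all $\lambda\in[0,1]$, $v\in X$,
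\[
\|v\|_{1/2}\le C\|v+\lambda Lv\|_{1/2}.
\]
\end{lemma}
\pf For a constant $\Lambda>0$ to be chosen, define
\[
\mu(\rho)=\exp\Big(-\Lambda\int_0^\rho\frac{h(r)}r\,dr\Big),\qquad\|v\|'=\sup_y\frac{\jp y^{1/2}|V(y)|}{\mu(|y|/N)}.
\]
Since $e^{-2\Lambda}\le\mu\le1$, it suffices to find $\Lambda$, independent of $N$, such that $\|Lv\|'\le\frac12$ whenever $\|v\|'\le1$ and $N$ is large. With $\rho=|z|/(N\sqrt s)$, (\ref{w3}) gives
\[
|w||v|(z,s)\le Cs^{-3/4}(|z|+\sqrt s)^{-1/2}h(\rho)\mu(\rho).
\]
The function $h(r)/r$ is nonincreasing and at most $1$, and its integral is $2$. So for $0<s<1$
\begin{gather*}
h(\rho)\mu(\rho)\le h(\rho)e^{-\Lambda(1-\sqrt s)h(\rho)}\mu(\sqrt s\rho)\le\min\Big\{1,\frac1{\Lambda(1-\sqrt s)}\Big\}\mu(|z|/N),\\
\mu(|z|/N)\le\exp\big(\Lambda\min\{|y-z|/N,2\}\big)\,\mu(|y|/N).
\end{gather*}
Split the integral defining $Lv(y,1)$ at $|y-z|=\sqrt N$, and apply (\ref{int}) with $D=0$ and $D=\sqrt N$. We get
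\[
\|Lv\|'\le Ce^{\Lambda/\sqrt N}\int_0^1\min\Big\{1,\frac1{\Lambda(1-\sqrt s)}\Big\}\frac{ds}{s^{3/4}\sqrt{1-s}}+\frac{Ce^{2\Lambda}}{\sqrt N},
\]
with $C$ independent of $\Lambda$. The integral tends to $0$ as $\Lambda\to\infty$. Choose first $\Lambda$ and then $N$ large.\qed

\medskip\noindent
\textbf{Proof of Theorem \ref{step}:} By (\ref{duh}),
\[
\F_{a'}(w+v)=\F_a(v)+Lv+\G(w\otimes w+H)-e^{t\Delta}\PP\dv(b\otimes b).
\]
In the term $Lv$ substitute $v=\F_a(v)+e^{t\Delta}a-\G(v\otimes v)$. This gives
\begin{equation}\label{factor}
\F_{a'}(w+v)=(I+L)\F_a(v)+\mathcal R(v),
\end{equation}
where
\[
\mathcal R(v)=L\big(e^{t\Delta}a-\G(v\otimes v)\big)+\G(w\otimes w+H)-e^{t\Delta}\PP\dv(b\otimes b).
\]
For $v\in\overline O$ the argument of $L$ here is bounded in the stronger norm $\|\cdot\|_1$. By (\ref{w3}) and Lemmas \ref{ker} and \ref{self}, $\sup_{\overline O}\|\mathcal R\|_{1/2}\to0$.

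The maps $(I+\lambda L)\F_a+\lambda\mathcal R$, $0\le\lambda\le1$, form a homotopy of compact perturbations of the identity. By properness, $\inf_{\partial O}\|\F_a\|_{1/2}>0$. So by Lemma \ref{lin} the homotopy has no zero on $\partial O$ when $N$ is large. Hence $\deg(\F_{a'},O',0)=\deg(\F_a,O,0)$, and $(a',O')$ is admissible.

Now let $u'\in\Z(a',O')$ and $v=u'-w\in O$. By (\ref{factor}) and Lemma \ref{lin}, $\|\F_a(v)\|_{1/2}=o(1)$. By properness, the distance from $v$ to $\Z(a,O)$ is $o(1)$. Since $W\to0$ locally uniformly, this proves i).

Next, $\sqrt\tau|G_\sigma|\le\|g\|_\infty$, so (\ref{w1}) gives $|W|\le\|b\|_\infty\|g\|_\infty+C/N$. By (\ref{boot}) and (\ref{w3}), $\min\{|U|,|W|\}\le(|U||W|)^{1/2}\le CN^{-1/4}$. With i), this proves ii).

Finally,
\[
u'\otimes u'-u\otimes u=w\otimes w+(w\otimes v+v\otimes w)+(v\otimes v-u\otimes u).
\]
The last bracket is bounded by $o(1)t^{-1/2}|x|^{-1}$. So iii) follows from (\ref{w4}), (\ref{w5}) and the weak convergence of $R_N$.\qed

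\medskip
We also have to control the solution during the short time in which the wave is present. Fix an integer $m>n/2+1$ and open sets $\Gamma',\Gamma\subset S$ with $\overline{\Gamma'}\subset\Gamma$. Put
\[
\|f\|_*=\|f\|_{H^{-m}(B_2)}+\sup_{S\setminus\Gamma}|f|.
\]
The case $\Gamma'=\Gamma=S$ is allowed, and the last term is then absent.

\begin{lemma}{\rm (Estimate uniform in time)}\label{unif}
In Theorem \ref{step}, let $b$ be supported in $\Gamma'$ and let $g(\sigma)=2\sin\sigma$. Then $\|w_0\|_*=o(1)$, $\|\PP\dv(b\otimes b)\|_*\le C_*\|b\|_\infty^2$, and
\[
\sup_{t>0}\|u'(t)-u(t)\|_*\le C_*\|b\|_\infty^2+o(1),
\]
where $C_*$ depends only on $n,m,\Gamma',\Gamma$.
\end{lemma}
\pf Let $\psi\in C_c^\infty(B_2)$. Sobolev's inequality for $|z|\le3$ and (\ref{oseen}) for $|z|\ge3$ give
\begin{equation}\label{test}
\sup_{s\ge0}|\nabla e^{s\Delta}\PP\psi(z)|\le C(n,m)\|\psi\|_{H^m}\jp z^{-n-1}.
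\end{equation}
Also $\sup_s|K(x-z,s)|\le C(n,\Gamma',\Gamma)\jp z^{-n-1}$ if $x\in S\setminus\Gamma$ and $z/|z|\in\Gamma'$. Therefore $\|e^{t\Delta}\PP\dv(b\otimes b)\|_*\le C_*\|b\|_\infty^2$ for $t\ge0$, and
\begin{equation}\label{star}
\|\G f(t)\|_*\le C_*\sup_z\int_0^\infty|f(z,s)|\,ds
\end{equation}
if $f$ vanishes outside the cone over $\Gamma'$. With $v=u'-w$, (\ref{duh}) gives
\begin{align*}
u'-u={}&w+e^{t\Delta}\PP\dv(b\otimes b)\\
&-\G(w\otimes w+w\otimes v+v\otimes w+H)-\G(v\otimes v-u\otimes u).
\end{align*}
The last term is $o(1)$ in $\|\cdot\|_1$, hence bounded by $o(1)/|x|$ for all $t$. The third term is estimated by (\ref{star}), (\ref{w4}) and (\ref{w5}), where now $\beta=2\cos^2\sigma$.

It remains to treat $w$. In $(w(t),\psi)=-\int A:\nabla\psi$ we have $G=2e^{-\tau}\sin N\phi$, with $\tau=N^2|\nabla\phi|^2t$, and
\[
\sin N\phi=-N^{-1}|\nabla\phi|^{-2}\nabla\phi\cdot\nabla\cos N\phi.
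\]
The coefficients $b_i\xi_je^{-\tau}|\nabla\phi|^{-2}\nabla\phi$ are bounded and Lipschitz in $B_2$, uniformly in $N$ and $t\ge0$. One integration by parts gives $|(w(t),\psi)|\le CN^{-1}\|\psi\|_{H^2}$. Since $w=0$ on $S\setminus\Gamma$, we get $\sup_{t\ge0}\|w(t)\|_*\le C/N$.\qed

\begin{lemma}{\rm (Iteration of the approximation theorem)}\label{iter}
Let $(a_0,O_0)$ be admissible, $\epsilon>0$, $\epsilon_j=2^{-j-1}\epsilon$, and $\rho_j\uparrow\infty$. For $j\ge0$ let $(a_{j+1},O_{j+1})$ be obtained from $(a_j,O_j)$ by Theorem \ref{step}, using $b_j,\phi_j,g_j,N_j$. Assume that $\sup_j\|b_j\|_\infty\|g_j\|_\infty<\infty$, and that the $o(1)$ terms of step $j$, with $R=\rho_j$, are at most $\epsilon_j$.

Then there are $u^j\in\Z(a_j,O_j)$, each a parent of the next, whose profiles $U^j$ are uniformly bounded and converge locally uniformly. The limit $U$ is the profile of a smooth scale-invariant solution $u$ of (\ref{ns}), and $|U-U^0|\le\epsilon$ in $B_{\rho_0}$.
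\end{lemma}
\pf In the compact space $\prod_j\Z(a_j,O_j)$, consider the sequences in which $u^j$ is a parent of $u^{j+1}$ for all $j\le l$. They form a nonempty closed set, which decreases with $l$. Take a sequence in the intersection. It has the stated properties by parts i) and ii) of Theorem \ref{step}. Equation (\ref{restart}) passes to the limit by dominated convergence, so $u$ is a smooth solution.\qed

\rk In our applications $\rho_j,b_j,\phi_j,g_j$ are chosen after step $j-1$, and $N_j$ is chosen last. So any finite list of $o(1)$ terms can be made small at step $j$.

The lemma also gives multiplicity. Let $(a,O)$ be admissible and $0\ne f\in\mathcal C$. Then $(a+sf,O)$ is admissible for small $s$. The compact sets $\Z(a+sf,O)$ are pairwise disjoint, because a solution determines its data. Given finitely many values of $s$, there are therefore $\rho_0$ and $\epsilon$ such that profiles from different sets are more than $2\epsilon$ apart in $L^\infty(B_{\rho_0})$. Iterations started from these pairs have distinct limits. To get infinitely many solutions with data $u_0$, it thus suffices to reach $u_0$ from each $a_0=a+sf$, with $\epsilon$ arbitrarily small and $\rho_0$ arbitrarily large.

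\section{Existence of forward self-similar solutions for arbitrary data}
In this section we prove Theorem \ref{thm1}. When no set $\Gamma$ is prescribed, we take $\Sigma=\Gamma=S$. Choose a nonempty open $\Gamma'$ with $\Sigma\subset\Gamma'$ and $\overline{\Gamma'}\subset\Gamma$. For $n\ge3$ let $\mathcal D$ be the space of fields in $\mathcal C$ which are smooth on $S$ and supported in $\Gamma'$. For $n=2$ let $\mathcal D$ consist of the fields $\alpha(\theta)x/|x|^2$, where $\alpha$ is a smooth function of the polar angle with mean zero. In both cases $w_0\in\mathcal D$ whenever $b$ is supported in $\Gamma'$. (For $n=2$, $w_0$ is the perpendicular gradient of a function of $\theta$.)

For a $(-1)$-homogeneous field $f$, Euler's relation gives, away from the origin,
\begin{equation}\label{euler}
\dv(f\otimes x)=(n-1)f,\qquad\dv(x\otimes f)=f+x\dv f.
\end{equation}
If $n\ge3$ and $c\ne0$ is a constant vector, choose orthonormal vectors $e,e'\perp c$ and put
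\begin{equation}\label{phase}
\phi_c(x)=\frac{x\cdot e'}{x\cdot e}.
\end{equation}
On $\{x\cdot e\ne0\}$ we have $\nabla\phi_c\ne0$ and $c\cdot\nabla\phi_c=0$. If $x_0$ is not parallel to $c$, we can arrange that $x_0\cdot e\ne0$.

\begin{lemma}{\rm (Decomposition into elementary pairs)}\label{dec}
Every $f\in\mathcal D$ is a finite sum $\sum_i\PP\dv(b_i\otimes b_i)$, where each $b_i$ is supported in $\Gamma'$ and belongs to an elementary pair.
\end{lemma}
\pf Let $n\ge3$. By (\ref{euler}), $f=\dv F$ with $F=(f\otimes x+x\otimes f)/n$. Fix a constant $M>\|F\|_\infty$. In any orthonormal basis,
\begin{align*}
F+(2n-1)MI={}&\sum_i(M+F_{ii})\,e_i\otimes e_i\\
&+\sum_{i<j}\sum_\pm\big(M\pm\tfrac12F_{ij}\big)(e_i\pm e_j)\otimes(e_i\pm e_j),
\end{align*}
and all coefficients are smooth and positive. Given $x_0\in S$, choose the basis so that none of the vectors $c=e_i,\ e_i\pm e_j$ is parallel to $x_0$. Then all the phases $\phi_c$ can be defined on a cap around $x_0$.

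Take finitely many $\chi_l\in C_c^\infty(\Gamma')$, each supported in such a cap, with $\sum\chi_l^2=1$ on the support of $f$. Multiply the identity for the $l$-th cap by $\chi_l^2$ and sum. This writes $F+(2n-1)M\sum\chi_l^2I$ as $\sum b_i\otimes b_i$, with $b_i$ of the required kind. The multiple of $I$ is annihilated by $\PP\dv$.

Let $n=2$ and $f=\alpha(\theta)x/|x|^2$. Take $M>\|\alpha\|_\infty$, and smooth $\chi_1,\chi_2$ supported in proper arcs with $\chi_1^2+\chi_2^2=1$. Put $b_i=\chi_i\sqrt{M+\alpha}\,x/|x|$, and let $\phi_i$ be a branch of $\theta$. By (\ref{euler}), $\sum\dv(b_i\otimes b_i)=f+M\nabla\log|x|$. Now apply $\PP$.\qed

\medskip\noindent
\textbf{Proof of Theorem \ref{thm1}:} {\it Step 1. Splitting the data.} We claim that there are an admissible pair $(a,O)$, an integer $m>n/2+1$ and $f_l\in\mathcal D$ with
\begin{equation}\label{appr}
\|a+f_l-u_0\|_*\to0.
\end{equation}

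Let $n\ge3$. By (\ref{euler}), $u_0=\dv A_0$ with $A_0=(u_0\otimes x-x\otimes u_0)/(n-2)$; this potential is also used in \cite{LZZ}. Take $\chi\in C_c^\infty(\Gamma')$ equal to $1$ near $\Sigma$, extended $0$-homogeneously, and put
\[
a=u_0-\dv(\chi A_0)=(1-\chi)u_0-A_0\nabla\chi\in\mathcal C.
\]
Note that $a=0$ if $\Sigma=S$. Mollify $\chi A_0$ on $S$, keeping the support in $\Gamma'$, and let $f_l$ be the divergences of the resulting antisymmetric $0$-homogeneous fields.

Let $n=2$. The equation $\dv u_0=0$ says that the angular component of $u_0|_S$ is a constant $c_0$ and that its radial component has mean zero. Put $a=c_0x^\perp/|x|^2$, and obtain $f_l$ by mollifying the radial component.

In both cases Lemma \ref{start} provides $O$. A distribution on $S$ has finite order, so (\ref{hom}) gives (\ref{appr}) for large $m$.

\smallskip
{\it Step 2. Choice of the waves.} Start from any admissible $(a_0,O)$ with $a_0\in a+\mathcal D$. We apply Theorem \ref{step} repeatedly, always with $g=2\sin\sigma$, and group the steps into stages.

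At the start of stage $l$ the datum is $a+f$ for some $f\in\mathcal D$. By Lemma \ref{dec}, write $f_l-f=\sum_i\PP\dv(b_i\otimes b_i)$. Choose an integer $M$ with $\sum_i\|b_i\|_\infty^2/M\le2^{-l}$. The stage consists of running $M$ times through the list of fields $b_i/\sqrt M$. By Lemma \ref{unif}, we may require that the norms $\|w_0\|_*$ in this stage sum to at most $2^{-l}$.

The stage ends at a datum in $a+\mathcal D$ which is within $2^{-l}$ of $a+f_l$ in $\|\cdot\|_*$. All its intermediate data are within $(C_*+1)2^{-l}$ of the segment from $a+f$ to $a+f_l$. Now number all steps consecutively, and let $b_j$ denote the field used at step $j$. We have shown that
\begin{equation}\label{small}
\|b_j\|_\infty\to0,\qquad\|a_j-u_0\|_*\to0.
\end{equation}

{\it Step 3. Choice of the frequencies.} Before step $j$, use (\ref{boot}) to choose $\rho_j\ge\rho_{j-1}+1$ such that every $u^j\in\Z(a_j,O_j)$ satisfies
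\[
|U^j(y)|\le\epsilon_j\ \hbox{ for }|y|\ge\rho_j,\qquad\|u^j(t)-a_j\|_*\le\epsilon_j\ \hbox{ for }t\le\rho_j^{-2}.
\]
Then take $N_j$ so large that the requirements of Step 2 and Lemma \ref{iter} hold, and that for every $u^{j+1}$ with parent $u^j$
\[
\|u^{j+1}(t)-u^j(t)\|_*\le\begin{cases}\epsilon_j&\hbox{for }t\ge\rho_j^{-2},\\ C_*\|b_j\|_\infty^2+\epsilon_j&\hbox{for all }t>0.\end{cases}
\]
The first bound comes from Theorem \ref{step} i) with $R=2\rho_j$, and the second from Lemma \ref{unif}.

\smallskip
{\it Step 4. The limit.} Let $u$ be the smooth solution given by Lemma \ref{iter}. Write $u=u^{j+1}+\sum_{i>j}(u^{i+1}-u^i)$ and note that $\sum_{i>j}\epsilon_i=\epsilon_j$. By Step 3 and Theorem \ref{step} ii),
\begin{align*}
|U(y)|&\le2\|b_j\|_\infty+3\epsilon_j&&\hbox{if }\rho_j\le|y|<\rho_{j+1},\\
\|u(t)-u_0\|_*&\le C_*\|b_j\|_\infty^2+\|a_j-u_0\|_*+3\epsilon_j&&\hbox{if }\rho_{j+1}^{-2}\le t\le\rho_j^{-2}.
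\end{align*}
By (\ref{small}), $U$ vanishes at infinity and $\|u(t)-u_0\|_*\to0$ as $t\to0+$. For $\psi\in C_c^\infty(B_{2R})$ we have
\[
(u(t)-u_0,\psi)=R^{n-1}\big(u(t/R^2)-u_0,\psi(R\,\cdot)\big),
\]
so a dyadic partition of unity gives convergence in $\mathcal S'$. The uniform convergence on $S\setminus\Gamma$ gives, by scaling, the asserted continuity up to $t=0$. The remarks after Lemma \ref{iter}, with $0\ne f\in\mathcal D$, give infinitely many solutions.

\smallskip
{\it Step 5. The H\"older bound.} Let $B$ be a ball compactly contained in the interior of the cone over $S\setminus\Gamma$. Let $\eta$ be a cutoff supported in that interior, with $\eta=1$ on $B$. Since $\eta\,u\otimes u$ is bounded,
\[
v=e^{t\Delta}(\eta u_0)-\int_0^te^{(t-s)\Delta}\dv(\eta\,u\otimes u)(s)\,ds
\]
is bounded in $C^\gamma(R^3)$ for $t\le1$. In $B$ the field $u-v$ is continuous up to $t=0$ and vanishes there, and $\omega={\rm curl}\,(u-v)$ solves the heat equation. Extended by zero to $t<0$, $\omega$ is still caloric, hence smooth. Interior Schauder estimates for $\Delta(u-v)=-\nabla\dv v-{\rm curl}\,\omega$ now bound $u(\cdot,t)$ in $C^\gamma_{\rm loc}(B)$.\qed

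\section{Initial data of forward self-similar weak solutions}
In this section $n\ge3$, and we prove Theorem \ref{thm2}. We begin with a right inverse of the divergence. By (\ref{hom}), a homogeneous distribution in $W^{-1,p}_{\rm loc}(R^n\setminus\{0\})$ restricts to an element of $W^{-1,p}(S)$.

\begin{lemma}\label{anti}
Let $1<p<\infty$ and let $f$ be a $(-1)$-homogeneous vector field with $f|_S\in W^{-1,p}(S)$. Then $f=\dv F$, where $F$ is symmetric and $0$-homogeneous and $\|F\|_{L^p(S)}\le C(n,p)\|f\|_{W^{-1,p}(S)}$.
\end{lemma}
\pf Let $f_1$ be the $(-1)$-homogeneous field obtained by projecting each component of $f|_S$ onto the spherical harmonics of degree one. These form the kernel of $\Delta_S+n-1$. So there is a $1$-homogeneous $v$ with $\Delta v=f-f_1$ and $\|v\|_{W^{1,p}(S)}\le C\|f\|_{W^{-1,p}(S)}$. Put
\[
F=\nabla v+(\nabla v)^T-(\dv v)I+\frac1n\Big(f_1\otimes x+x\otimes f_1-\frac{\dv f_1}{n-1}\,x\otimes x\Big).
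\]
The terms containing $v$ have divergence $\Delta v$. The remaining terms have divergence $f_1$, by (\ref{euler}) applied to $f_1$ and to $x\dv f_1$.\qed

\rk This proves the last assertion of Theorem \ref{thm2}. Indeed $BMO^{-1}\subset H^{-1}_{\rm loc}$, and locally finite measures lie in $W^{-1,p}_{\rm loc}$ for $1<p<n/(n-1)$.

\medskip\noindent
\textbf{Proof of Theorem \ref{thm2}:} Clearly (C) implies (A).

\smallskip
{\it (B) implies (C).} Say that $a\in\mathcal C$ has {\it defect at most $\delta$} if $u_0-a=\dv F+\nabla q$, with $F$ symmetric and $0$-homogeneous and $\|F\|_{L^1(S)}\le\delta$. We start from an admissible pair with $a_0=sf$, where $0\ne f\in\mathcal C$ and $s$ is small. By (B) and Lemma \ref{anti}, its defect is finite. We claim that a defect at most $\delta$ can be reduced to at most $\delta/2$ by finitely many applications of Theorem \ref{step}, with all sufficiently large frequencies, such that
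\begin{equation}\label{budget}
\sum_i\int_S|b_i|^2\le C(n)\delta,\qquad\|b_i\|_\infty\|g_i\|_\infty\le C(n).
\end{equation}

Approximate $F$ in $L^1(S)$, within $\delta/8$, by a nonzero symmetric simple function $\tilde F$. Each value of $\tilde F+2|\tilde F|I$ is nonnegative definite. By diagonalizing it and subdividing the terms, we write it as a sum of matrices $c\otimes c$ with $0<|c|\le1$. Thus $\tilde F+2|\tilde F|I=\sum_i1_{E_i}c_i\otimes c_i$, and taking traces gives $\sum|c_i|^2|E_i|\le C(n)\delta$.

The phase $\phi_i=\phi_{c_i}$ of (\ref{phase}) is defined outside a closed null subset of $S$. Approximate $1_{E_i}$ in $L^1(S)$ by a smooth $\chi_i$ which vanishes near this set and satisfies $0\le\chi_i\le1$. With $b_i=\chi_ic_i$ we obtain elementary pairs such that
\begin{equation}\label{simple}
\Big\|F+2|\tilde F|I-\sum_ib_i\otimes b_i\Big\|_{L^1(S)}\le\frac\delta4,\qquad\sum_i|c_i|^2\int_S\chi_i\le C(n)\delta.
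\end{equation}

Fix $\bar g\in C_c^\infty(0,2\pi)$ with $\fint\bar g=0$ and $\fint\bar g^2=2$. For a constant $\Lambda\ge1$ let $\theta_i=|c_i|/\Lambda$. Let $g_i$ be the periodic function equal to $\theta_i^{-1}\bar g(\sigma/\theta_i^2)$ on $(0,2\pi)$. Then
\[
\fint g_i=0,\qquad\fint g_i^2=2,\qquad\|b_i\|_\infty\|g_i\|_\infty\le C\Lambda,\qquad\fint|g_i|\le C|c_i|/\Lambda,
\]
with $C$ absolute. Apply Theorem \ref{step} with $(b_i,\phi_i,g_i)$, one after another. Since $b_i\cdot\nabla\phi_i=0$, the initial value of the $i$-th wave is
\[
w_{0,i}=\dv\big[(b_i\otimes\xi_i+\xi_i\otimes b_i)g_i(N\phi_i)\big]-2g_i(N\phi_i)\dv(\xi_i\otimes b_i).
\]
As $N\to\infty$ the last term tends to zero weakly in $L^2(S)$, hence strongly in $H^{-1}(S)$. By Lemma \ref{anti}, $w_{0,i}=\dv F_i$ with $F_i$ symmetric and $0$-homogeneous, and
\[
\limsup_{N\to\infty}\|F_i\|_{L^1(S)}\le2\int_S|b_i|\,\fint|g_i|\le\frac C\Lambda\,|c_i|^2\int_S\chi_i.
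\]
By (\ref{simple}) we can fix $\Lambda=\Lambda(n)$ so that $\sum\|F_i\|_{L^1(S)}\le\delta/4$ for large frequencies. Modulo gradients, $u_0$ minus the new datum is the divergence of $F+2|\tilde F|I-\sum b_i\otimes b_i-\sum F_i$. This proves the claim.

Repeat this stage indefinitely, and let $u^j\to u$ be given by Lemma \ref{iter}. By (\ref{budget}) and Theorem \ref{step} iii), $u^j\otimes u^j$ is Cauchy in $L^1(Q)$. A scale-invariant matrix field $f$ satisfies $\int_0^{R^2}\!\int_{B_R}|f|=R^n\|f\|_{L^1(Q)}$. Summing over dyadic $R$, we obtain
\begin{equation}\label{conv}
u^j\otimes u^j\to u\otimes u\quad\hbox{in }L^1\big(R^n\times(0,T);\jp z^{-n-1}dzds\big)\ \hbox{ for all }T<\infty.
\end{equation}
Also $u^j\to u$ pointwise, with $|u^j|\le Ct^{-1/2}$. Each $u^j$ is a weak solution with data $a_j$. Along the ends of the stages the defects tend to zero, so $(a_j,\psi)\to(u_0,\psi)$ for divergence-free test fields $\psi$. Hence $u$ satisfies (\ref{weak}).

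To obtain (\ref{mild}), note that $u_0-a=\dv F+\nabla q$ implies $e^{t\Delta}(u_0-a)=K(t)*F$. Indeed, the difference is caloric, divergence free and curl free, hence independent of $t$. Being smooth and scale-invariant, it vanishes. So $e^{\Delta}a_j\to e^{\Delta}u_0$ pointwise along the ends of the stages. In $\G(u^j\otimes u^j)(y,1)$ we pass to the limit by (\ref{conv}) for $s\le1/2$, and by dominated convergence for $s\ge1/2$. This gives (\ref{mild}), with absolute convergence, for $t=1$ and hence for all $t$.

For a Schwartz field $\psi$, (\ref{test}) and a partition of unity give $\sup_s|\nabla e^{s\Delta}\PP\psi|\le C(\psi)\jp z^{-n-1}$. So (\ref{mild}) and (\ref{conv}) imply that $u(t)\to u_0$ in $\mathcal S'$. Multiplicity follows from the remarks after Lemma \ref{iter}.

\smallskip
{\it (A) implies (B).} Let $\eta\in C_c^\infty(B_1)$ be even with integral $1$, and put $\eta_r=r^{-n}\eta(\cdot/r)$. Let $\zeta\in C_c^\infty([0,1))$ with $\zeta(0)=1$. For a divergence-free $\psi\in C_c^\infty(B_3)$ we use $\Psi=\zeta(t)\,\eta_{\sqrt t}*\psi$ in (\ref{weak}). This field is smooth up to $t=0$, because the convolution is a smooth even function of $\sqrt t$. Since $\nabla\hat\eta(0)=0$,
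\[
\big|(\partial_t-|\xi|^2)\hat\eta(\sqrt t\,\xi)\big|\le\frac{C|\xi|^2}{1+t|\xi|^2},\qquad\xi\in R^n,
\]
and Plancherel's theorem gives $\|(\partial_t+\Delta)\Psi\|_{L^2(R^n\times(0,1))}\le C\|\psi\|_{H^1}$. Put
\[
F'=\int_0^1\zeta(t)\,\eta_{\sqrt t}*(u\otimes u)(t)\,dt.
\]
This field is symmetric and locally integrable, and (\ref{weak}) yields $|(u_0-\dv F',\psi)|\le C\|\psi\|_{H^1}$. By the Hahn-Banach and de Rham theorems,
\[
u_0=\dv F'+f'+\nabla q'\quad\hbox{in }B_3,\qquad f'\in H^{-1}(B_3).
\]

Fix $1<p<n/(n-1)$, so that $L^1_{\rm loc}\subset W^{-1,p}_{\rm loc}$. Then $\Delta q'=-\dv\dv F'-\dv f'\in W^{-3,p}_{\rm loc}$, and so $q'\in W^{-1,p}_{\rm loc}(B_3)$. Take a smooth radial $\chi$ supported in $\{1<|x|<2\}$ with $\int_0^\infty\chi(r)\,dr/r=1$. Then
\[
\chi u_0=\dv(\chi F')+\nabla(\chi q')+f'',\qquad f''=\chi f'-F'\nabla\chi-q'\nabla\chi\in W^{-1,p}.
\]
Apply to this identity the operation $f\mapsto\int_0^\infty f(\lambda x)\,d\lambda$. On compact subsets of $R^n\setminus\{0\}$ it involves only a compact range of $\lambda>0$. We obtain $u_0=\dv F+\nabla q+f$ away from the origin. Here $F=\int_0^\infty(\chi F')(\lambda x)\,d\lambda/\lambda$ is symmetric, $0$-homogeneous and locally integrable, $q$ is $0$-homogeneous, and $f$ is $(-1)$-homogeneous with $f|_S\in W^{-1,p}(S)$. By homogeneity the identity holds in $R^n$. By Lemma \ref{anti}, $f$ can be absorbed into $\dv F$.\qed

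\rk A scale-invariant $u$ is in $L^2_{\rm loc}(R^n\times[0,\infty))$ exactly when $\int|U|^2\jp y^{-n}dy<\infty$. Condition (B) forces $u_0\in W^{-2,p}_{\rm loc}$ for $1<p<n/(n-1)$, by the argument just used for $q'$. For rougher data this integral therefore diverges for every solution as in Theorem \ref{thm1}. So the conclusion $U(y)\to0$ there cannot be improved to $U(y)=O((\log|y|)^{-\nu})$ for any $\nu>1/2$.

\begin{thebibliography}{99}
\bibitem{AB} D. Albritton, T. Barker, {\it Global weak Besov solutions of the Navier-Stokes equations and applications}, Arch. Ration. Mech. Anal. 232 (2019).
\bibitem{AGKR} D. Albritton, J. Guillod, M. Korobkov, X. Ren, {\it Forward self-similar solutions to the 2D Navier-Stokes equations}, arXiv:2601.03161.
\bibitem{BP} J. Bourgain, N. Pavlovi\'c, {\it Ill-posedness of the Navier-Stokes equations in a critical space in 3D}, J. Funct. Anal. 255 (2008).
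\bibitem{BT1} Z. Bradshaw, T.-P. Tsai, {\it Forward discretely self-similar solutions of the Navier-Stokes equations II}, Ann. Henri Poincar\'e 18 (2017).
\bibitem{BT2} Z. Bradshaw, T.-P. Tsai, {\it Discretely self-similar solutions to the Navier-Stokes equations with Besov space data}, Arch. Ration. Mech. Anal. 229 (2018).
\bibitem{BT3} Z. Bradshaw, T.-P. Tsai, {\it Discretely self-similar solutions to the Navier-Stokes equations with data in $L^2_{\rm loc}$ satisfying the local energy inequality}, Anal. PDE 12 (2019).
\bibitem{BV} T. Buckmaster, V. Vicol, {\it Nonuniqueness of weak solutions to the Navier-Stokes equation}, Ann. of Math. 189 (2019).
\bibitem{CW} D. Chae, J. Wolf, {\it Existence of discretely self-similar solutions to the Navier-Stokes equations for initial value in $L^2_{\rm loc}(R^3)$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem{CLY} Z. Chen, S. Liu, Z. Yin, {\it Uniqueness and non-uniqueness of smooth solutions to the incompressible Navier-Stokes equations in critical Besov spaces $\dot B^{-1}_{\infty,q}$}, arXiv:2611.25612.
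\bibitem{CDP} A. Cheskidov, M. Dai, S. Palasek, {\it Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier-Stokes equations}, arXiv:2511.09556.
\bibitem{CH} A. Cheskidov, H. Hou, {\it Global existence of smooth solutions to the Navier-Stokes equations for initial data with infinite energy}, arXiv:2610.18797.
\bibitem{CP} M. P. Coiculescu, S. Palasek, {\it Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data}, arXiv:2503.14699.
\bibitem{GLX} C. Gui, H. Liu, C. Xie, {\it On the forward self-similar solutions to the two-dimensional Navier-Stokes equations}, arXiv:2601.03833.
\bibitem{Hor} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{HWY} T. Hou, Y. Wang, C. Yang, {\it Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation}, arXiv:2509.25116.
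\bibitem{JS} H. Jia, V. \v Sver\'ak, {\it Local-in-space estimates near initial time for weak solutions of the Navier-Stokes equations and forward self-similar solutions}, Invent. Math. 196 (2014); numbering as in arXiv:1204.0529.
\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin, V. \v Sver\'ak, {\it Liouville theorems for the Navier-Stokes equations and applications}, Acta Math. 203 (2009).
\bibitem{KT} H. Koch, D. Tataru, {\it Well-posedness for the Navier-Stokes equations}, Adv. Math. 157 (2001).
\bibitem{LMZ} B. Lai, C. Miao, X. Zheng, {\it Forward self-similar solutions of the Navier-Stokes equations in $R^n$}, arXiv:2609.33316.
\bibitem{LZZ} B. Lai, R. Zhang, X. Zheng, {\it Smooth forward self-similar solutions of the incompressible Navier-Stokes equations in high dimensions}, arXiv:2611.22463.
\bibitem{Nash} J. Nash, {\it $C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).
\end{thebibliography}
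\end{document}
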